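\documentclass[11pt]{amsart}
\usepackage[top=3cm, bottom=3cm, left=2.5cm, right=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\textbf{Remark}}
\newtheorem{q}[thm]{\textbf{Question}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rey}{\mathrm{Re}}

\begin{document}

\title[Viscous vortex rings at arbitrary Reynolds number]{Decay and distance of travel of viscous vortex rings at arbitrary Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider axisymmetric swirl-free Navier--Stokes flows in $\R^3$ with non-negative vorticity and ask whether Saffman's 1970 law for the slowing down of a vortex ring holds independently of the Reynolds number. We prove Saffman's formula as an upper bound on the speed, with explicit constants, and as a two-sided bound on the position, for all times and all Reynolds numbers. In particular, a ring of given shape with circulation $\Gamma$ and radius $R$ travels a total distance comparable to $\Gamma R/\nu$. We also determine the rate of convergence to the self-similar Stokes ring with the optimal dependence on the Reynolds number. For planar vortex pairs, we show that the energy stays between two negative powers of $1+\nu t$, uniformly in the viscosity. The proofs are based on inequalities for Newton potentials of non-negative functions in $\R^5$ and $\R^4$.
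\end{abstract}

\maketitle

\section{Introduction}

\subsection{Viscous vortex rings}
We consider axisymmetric solutions $u=u_re_r+u_ze_z$ of the Navier--Stokes equations in $\R^3$ with viscosity $\nu>0$. For the vorticity $\omega=\partial_zu_r-\partial_ru_z$, the function $\xi=\omega/r$ satisfies
\begin{equation}
\partial_t\xi+u\cdot\nabla\xi=\nu\left(\partial_r^2+\frac{3}{r}\partial_r+\partial_z^2\right)\xi,\qquad \xi|_{t=0}=\xi_0, \label{eq:NS}
\end{equation}
and $u$ is recovered from $\xi$ by the Biot--Savart law.

\begin{defn}[Viscous vortex ring]
A viscous vortex ring is a solution of \eqref{eq:NS} whose initial datum $\xi_0\not\equiv0$ is non-negative, bounded, and compactly supported.
\end{defn}

Such a solution exists globally, is unique, and is smooth and non-negative for $t>0$ \cite{La68}, \cite{UY68}, \cite[Theorem 1.1]{GS15}. Its energy, enstrophy, impulse, and position are
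\begin{equation}
E=\frac12\int_{\R^3}|u|^2dx,\quad Z=\int_{\R^3}\omega^2dx,\quad P=\frac12\int_{\R^3}r^2\xi\,dx,\quad X=\frac{1}{2P}\int_{\R^3}z\,r^2\xi\,dx. \label{eq:Q}
\end{equation}
The impulse is conserved. We place the origin so that $X(0)=0$ and, following Saffman \cite{Sa70}, call $U=X'$ the speed of the ring. We define the initial circulation $\Gamma$, the radius $R$, the Reynolds number, and the diffusive time $\tau$ by
\begin{equation*}
\Gamma=\frac{1}{2\pi}\int_{\R^3}\xi_0\,dx,\qquad P=\pi\Gamma R^2,\qquad \Rey=\frac{\Gamma}{\nu},\qquad \tau=\frac{\nu t}{R^2}.
\end{equation*}

For a ring whose core is no longer thin, Saffman \cite{Sa70} proposed on dimensional grounds the law
\begin{equation}
U(t)=\frac{P}{k}\left(R^2+k'\nu t\right)^{-\frac32} \label{eq:Saffman}
\end{equation}
with numerical constants $k$ and $k'$. According to \eqref{eq:Saffman}, the position is comparable to
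\begin{equation}
S(t)=\Lambda\left(1-\frac{1}{\sqrt{1+\tau}}\right),\qquad \Lambda=\frac{\Gamma R}{\nu}=R\,\Rey, \label{eq:S}
\end{equation}
and the ring comes to rest after about $\Rey$ radii. Maxworthy \cite{Ma72} proposed instead an entrainment model for laminar rings at large Reynolds number, in which $U$ decays like $t^{-1}$ and the distance grows logarithmically.

The exponent $3/2$ is that of the linearized equations. But a flow of impulse $P$ and size $\sqrt{\nu t}$ has Reynolds number of order $\Rey/\tau$. Linearization therefore gives no information for $1\ll\tau\ll\Rey$, where the two predictions differ.

\begin{q}\label{q:Q}
Does a viscous vortex ring slow down at least as fast as \eqref{eq:Saffman} at every Reynolds number? How far does it travel?
\end{q}

\subsection{The statement of the main results}
We answer Question \ref{q:Q} without assuming that the ring is thin or close to a steady Euler flow. Let $j=4.4934\cdots$ be the first positive zero of the Bessel function $J_{3/2}$. We associate a length to the energy by
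\begin{equation}
\ell(t)=\left(\frac{5P^2}{8\pi E(t)}\right)^{\frac13},\qquad \ell_0=\ell(0). \label{eq:ell}
\end{equation}
For two-sided estimates, we measure the shape of the datum by a number $K\geq1$ such that
\begin{equation}
0\leq\xi_0\leq \frac{K\Gamma}{R^3},\qquad \operatorname{spt}\xi_0\subset\{|x|\leq KR\}. \label{eq:K}
\end{equation}
Every datum satisfies \eqref{eq:K} for some $K$. The condition does not involve $\nu$, and it is invariant under dilations and changes of amplitude. We denote absolute positive constants by $c,C$, and positive constants depending only on $K$ by $c_K,C_K$.

\begin{thm}\label{t:main}
Every viscous vortex ring has the following properties for all $\nu>0$ and $t>0$.
\begin{itemize}
\item[(i)] (Speed)
\begin{equation}
\frac{E(t)}{2P}\leq U(t)\leq\frac{2E(t)}{P}\leq\frac{5P}{4\pi}\left(\ell_0^2+\frac45j^2\nu t\right)^{-\frac32}. \label{eq:speed}
\end{equation}
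\item[(ii)] (Fluid velocity)
\begin{equation}
U(t)\leq\|u(t)\|_{L^\infty}\leq CP(\nu t)^{-\frac32},\qquad \int_0^\infty\|u(s)\|_{L^\infty}ds\leq C\,\frac{\Gamma R}{\nu}. \label{eq:vel}
\end{equation}
\item[(iii)] (Distance) The limit $X_\infty=\lim_{t\to\infty}X(t)$ exists and
\begin{equation}
\frac{E(0)^2}{8P^2\|\xi_0\|_{L^\infty}}\leq\nu X_\infty\leq\frac{25P}{8\pi j^2\ell_0}. \label{eq:range}
\end{equation}
Under \eqref{eq:K}, the whole trajectory obeys Saffman's law:
\begin{equation}
c_KS(t)\leq X(t)\leq C_KS(t). \label{eq:traj}
\end{equation}
\end{itemize}
\end{thm}

The bounds in \eqref{eq:range} depend only on the initial datum. For instance, Hill's vortex of radius $a$ and speed $W$ has $\|\xi_0\|_{L^\infty}=15W/(2a^2)$, $P=2\pi a^3W$, and $E(0)=10\pi a^3W^2/7$. It therefore travels a distance
\begin{equation*}
0.0085\,\frac{Wa^2}{\nu}\leq X_\infty\leq0.26\,\frac{Wa^2}{\nu}\qquad\text{for every }\nu>0.
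\end{equation*}
The estimate \eqref{eq:speed} also shows that, for the flows considered here, a $t^{-1}$ law cannot persist on a range $1\leq\tau\leq\tau_*$ with $\tau_*\to\infty$ as $\Rey\to\infty$.

Gallay--\v{S}ver\'ak \cite[Theorem 1.1]{GS15} showed that every viscous vortex ring is asymptotic as $t\to\infty$ to the Stokes ring
\begin{equation*}
\xi_S(x,t)=\frac{2\pi P}{(4\pi\nu t)^{5/2}}e^{-\frac{|x|^2}{4\nu t}};
\end{equation*}
see Vila \cite{Vi22} for higher order terms. Our second result tells how long this takes. We set
\begin{equation*}
\delta(t)=\frac{1}{2P}\int_{\R^3}r^2|\xi-\xi_S|\,dx,\qquad \sigma=\frac{1}{2P}\int_{\R^3}|x|\,r^2\xi_0\,dx.
\end{equation*}

\begin{thm}\label{t:final}
Every viscous vortex ring satisfies
\begin{equation}
\delta(t)\leq C\,\frac{\sigma+\Lambda}{\sqrt{\nu t}},\qquad t>0. \label{eq:F1}
\end{equation}
If \eqref{eq:K} holds and $\Rey\geq1$, then
\begin{equation}
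c_K\frac{\Rey}{\Rey+\sqrt{\tau}}\leq\delta(t)\leq C_K\frac{\Rey}{\Rey+\sqrt{\tau}},\qquad t>0. \label{eq:F2}
\end{equation}
\end{thm}

Thus $\xi_S$ becomes a good approximation exactly when $\tau\gg\Rey^2$. The Stokes ring is centered here at the initial position, as in \cite{GS15}, and the lower bound comes from the displacement of the ring. We do not claim that it holds for other choices of the center.

The closest earlier works at large Reynolds number concern thin rings. Feng--\v{S}ver\'ak \cite{FS15} constructed the solution issuing from a circular filament, and Gallay--\v{S}ver\'ak \cite{GS19} proved its uniqueness. The work \cite[Theorem 1.1]{GS24} justified the Kelvin--Saffman formula for its speed for $\tau\leq\Rey^{\alpha-1}$ with a small $\alpha>0$, that is, over a distance of order $R\,\Rey^{\alpha}\log\Rey$. That result describes the core in much more detail than ours. Theorems \ref{t:main} and \ref{t:final} apply to general data and continue past the time at which the thin core is lost. To our knowledge, the decay rate \eqref{eq:Saffman} was not previously available with constants independent of $\Rey$.

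One part of \eqref{eq:Saffman} remains open. We obtain a matching lower bound on the instantaneous speed, uniformly in $\Rey$, only for $\tau\leq c_K$ and for $\tau\geq\Rey^2$ (Remark \ref{r:gap}). The estimate \eqref{eq:traj} on the position has no such restriction.

\subsection{Research on decaying vortices}

\subsubsection{Physical background}
Weigand--Gharib \cite{WG97} found that Saffman's model fits the measured speed of laminar rings at Reynolds numbers between $830$ and $1650$. Rott--Cantwell \cite{RC93} computed the drift of the Stokes ring. Fukumoto--Kaplanski \cite{FK08} described the whole life of a ring in the low Reynolds number approximation and found a finite distance of travel; see also the review \cite{Fu10}.

\subsubsection{Decay estimates}
Algebraic decay of the energy of a fixed Navier--Stokes flow is classical \cite{Sc85}, \cite{Wi87}, but the constants deteriorate as the Reynolds number grows. The idea of deriving decay estimates that do not depend on the transport term from sharp functional inequalities goes back to Carlen--Loss \cite{CL95}. In the inviscid case, Guo--Jeong--Zhao \cite{GJZ} recently tracked a concentrated ring for all times by means of macroscopic quantities.

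\subsubsection{Vortex pairs}
The planar counterpart of a ring is a solution of
\begin{equation}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega\quad\text{in }\R^2 \label{eq:2D}
\end{equation}
which is odd in $x_2$ and non-negative in $\R^2_+=\{x_2>0\}$. Dolce--Gallay \cite{DG} described the flow issuing from two point vortices up to $\Rey^{\alpha}$ advection times for every $\alpha<1$. Later times have been studied asymptotically and numerically, e.g., \cite{CR88}, \cite{KX21}. In this setting, we can bound the energy from both sides for all times. Let $c_0=3.8317\cdots$ be the first positive zero of $J_1$ and let $\beta=-J_0(c_0)=0.4027\cdots$.

\begin{thm}\label{t:pair}
Let $\omega_0\not\equiv0$ be bounded, compactly supported, odd in $x_2$, and non-negative in $\R^2_+$. For the solution of \eqref{eq:2D}, set $E=\frac12\int_{\R^2_+}|u|^2dx$, $Z=\int_{\R^2_+}\omega^2dx$, and $P=\int_{\R^2_+}x_2\omega\,dx$. Then, for all $\nu>0$ and $t\geq0$,
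\begin{equation}
\left(1+\beta\frac{Z(0)}{E(0)}\nu t\right)^{-\frac1\beta}\leq\frac{E(t)}{E(0)}\leq\left(1+\pi c_0^2\frac{E(0)}{P^2}\nu t\right)^{-1}. \label{eq:pair}
\end{equation}
\end{thm}

We do not expect the exponent $1/\beta=2.48\cdots$ to be optimal.

\subsection{The idea of the proof: positivity in five dimensions}
We regard $\xi$ as a non-negative function on $\R^5$, as in Ni \cite{Ni80}. Up to constants, $P$ is then its integral, $Z$ is its squared $L^2$-norm, and $E$ is its Newtonian energy. These three quantities satisfy the sharp inequality
\begin{equation}
Z\geq\frac{6j^2}{5}\frac{E}{\ell^2}. \label{eq:EZP}
\end{equation}
Since $P$ is conserved, \eqref{eq:EZP} closes the energy identity $E'=-\nu Z$ without any estimate of the nonlinear term.

The velocity is not divergence free in $\R^5$. Nevertheless, \eqref{eq:NS} can be written there as $\partial_t\xi+\nabla\cdot F=\nu\Delta\xi$ with an explicit flux $F$. The sign of $\xi$ implies that the integral of the axial component of $F$ lies between two positive multiples of $E$, and this controls the position. The $L^1$-norm of $F$ is integrable in time, and this gives the convergence to $\xi_S$.

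For pairs, we use the sign in a second way. Truncating the Newton kernel lowers the energy of a non-negative function. It follows that the spectrum of the vorticity cannot concentrate near one wave number, and this forces $E/Z$ to grow at least linearly in $\nu t$.

We prove Theorems \ref{t:main}, \ref{t:final}, and \ref{t:pair} in Sections 2, 3, and 4, respectively. Appendix A contains the sup-norm estimates for $\xi$.

\section{The speed and the distance}

We first establish \eqref{eq:EZP} and the conservation law. We then estimate the fluid velocity and deduce Theorem \ref{t:main}.

\subsection{The energy inequality}
For $n\geq3$, let $G(y)=|y|^{2-n}/\gamma_n$ be the Newton kernel in $\R^n$, where $\gamma_n=(n-2)|\mathbb{S}^{n-1}|$. Thus $\gamma_4=4\pi^2$ and $\gamma_5=8\pi^2$. Let $j_n^2$ be the first Dirichlet eigenvalue of the unit ball, so that $j_4=c_0$ and $j_5=j$.

The following is a form of the $L^2$ case of the Lane--Emden inequality; cf. \cite{LO81}. For $n=4$ and cylindrically symmetric functions, it is equivalent to the sharp energy inequality in the half-plane of Abe--Choi--Jeong \cite[Theorem 1.4]{ACJ}, whose optimizer is the Lamb dipole; see also \cite{AJY}. We include a short proof, since we need $n=5$ and the level set bound.

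\begin{lem}\label{l:LE}
Let $0\leq g\in L^1\cap L^\infty(\R^n)$, $M=\int g\,dy>0$, and $\varphi=G*g$. Then, for every $a>0$,
\begin{equation}
\left|\left\{\varphi>\frac{M}{\gamma_na^{n-2}}\right\}\right|\leq|B(0,a)|, \label{eq:level}
\end{equation}
\begin{equation}
\int_{\R^n}\varphi g\,dy\leq\frac{M^2}{\gamma_na^{n-2}}+\frac{a^2}{j_n^2}\int_{\R^n}g^2dy. \label{eq:LE}
\end{equation}
Equality holds in \eqref{eq:LE} if $g$ is the first Dirichlet eigenfunction of $B(0,a)$, extended by zero.
\end{lem}

\begin{proof}
We set $\lambda=M/(\gamma_na^{n-2})$. Since $\varphi$ is continuous and vanishes at infinity, $\Omega=\{\varphi>\lambda\}$ is open and bounded. We decompose $\varphi=v+w$ with $v=\min\{\varphi,\lambda\}$ and $w=(\varphi-\lambda)_+$. Testing $-\Delta\varphi=g$ with $v$ gives
\begin{equation*}
\int|\nabla v|^2dy=\int gv\,dy\leq\lambda M.
\end{equation*}
Since $v/\lambda=1$ on $\Omega$, the capacity of $\Omega$ is at most $M/\lambda=\gamma_na^{n-2}$, which is the capacity of $B(0,a)$. Among sets of given volume, the ball minimizes both the capacity and the first Dirichlet eigenvalue \cite{PS51}. The first fact gives \eqref{eq:level}. The second then gives $\|w\|_{L^2}\leq(a/j_n)\|\nabla w\|_{L^2}$. Testing with $w$, we obtain
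\begin{equation*}
\|\nabla w\|_{L^2}^2=\int gw\,dy\leq\frac{a}{j_n}\|g\|_{L^2}\|\nabla w\|_{L^2}.
\end{equation*}
Thus $\int gw\,dy\leq(a/j_n)^2\|g\|_{L^2}^2$, and adding the bound for $\int gv\,dy$ yields \eqref{eq:LE}. For the eigenfunction, $\varphi=\lambda$ on $\partial B(0,a)$ by Newton's theorem. Hence $\varphi=\lambda+(a/j_n)^2g$ in the ball, and equality holds.
\end{proof}

\subsection{The conservation law}
Let $\xi$ be a viscous vortex ring. We write $y=(y',z)\in\R^4\times\R$ and identify functions of $(r,z)$ with functions on $\R^5$ by $r=|y'|$. For such functions, $dy=\pi r^2dx$. In the rest of this section and in Section 3, $\nabla$ and $\Delta$ act in $\R^5$.

For $\varphi=G*\xi$, the Stokes stream function is $r^2\varphi$ and
\begin{equation}
u_r=-r\partial_z\varphi,\qquad u_z=2\varphi+r\partial_r\varphi. \label{eq:BS}
\end{equation}
The quantities \eqref{eq:Q} become
\begin{equation}
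M:=\int\xi\,dy=2\pi P,\qquad D:=\int|\nabla\varphi|^2dy=\int\varphi\xi\,dy=2\pi E,\qquad\int\xi^2dy=\pi Z, \label{eq:5D}
\end{equation}
and $X=M^{-1}\int z\xi\,dy$. The equation \eqref{eq:NS} reads
\begin{equation*}
\partial_t\xi+b\cdot\nabla\xi=\nu\Delta\xi,\qquad b=(-y'\partial_z\varphi,\ 2\varphi+y'\cdot\nabla_{y'}\varphi),\qquad|b|=|u|.
\end{equation*}

We recall the qualitative facts that justify the computations below. For fixed $\nu$, the drift $b$ is bounded on bounded time intervals and is smooth with bounded derivatives for $t>0$. By Gaussian bounds for parabolic equations with bounded coefficients \cite{Ar68} and interior estimates, $\xi(t)$ is a Schwartz function, locally uniformly in $t>0$. It is continuous up to $t=0$ in polynomially weighted $L^p$ spaces for $p<\infty$. In particular, $\varphi=O(|y|^{-3})$ and $\nabla\varphi=O(|y|^{-4})$. The energy identity and the maximum principle give
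\begin{equation}
E'=-\nu Z,\qquad\|\xi(t)\|_{L^\infty}\leq\|\xi_0\|_{L^\infty}. \label{eq:basic}
\end{equation}

\begin{prop}\label{p:flux}
The function $\xi$ satisfies
\begin{equation}
\partial_t\xi+\nabla\cdot F=\nu\Delta\xi,\qquad F=b\xi+|\nabla\varphi|^2e_z-2\partial_z\varphi\nabla\varphi, \label{eq:CL}
\end{equation}
and $|F|\leq|u|\xi+|\nabla\varphi|^2$.
\end{prop}

\begin{proof}
Since $\nabla\cdot b=-2\partial_z\varphi$, we have $b\cdot\nabla\xi=\nabla\cdot(b\xi)+2\xi\partial_z\varphi$. By $\xi=-\Delta\varphi$,
\begin{equation*}
2\xi\partial_z\varphi=\nabla\cdot\left(|\nabla\varphi|^2e_z-2\partial_z\varphi\nabla\varphi\right).
\end{equation*}
The vector in parentheses has length $|\nabla\varphi|^2$.
\end{proof}

The identity \eqref{eq:U} below is the Helmholtz--Lamb formula used by Saffman \cite{Sa70}, written in $\R^5$. The sign of $\xi$ enters through a symmetrization of the kernel, as in the planar argument of Iftimie--Sideris--Gamblin \cite{ISG99}.

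\begin{lem}\label{l:speed}
We have $U=M^{-1}\int F_z\,dy$ and $E/(2P)\leq U\leq2E/P$.
\end{lem}

\begin{proof}
The first assertion follows by multiplying \eqref{eq:CL} by $z$. We set $D_z=\int|\partial_z\varphi|^2dy$. We multiply $\xi=-\Delta\varphi$ by $y'\cdot\nabla_{y'}\varphi$ and by $z\partial_z\varphi$ and integrate by parts to obtain
\begin{equation}
\int\xi\,y'\cdot\nabla_{y'}\varphi\,dy=(D-D_z)-2D,\qquad\int\xi\,z\partial_z\varphi\,dy=D_z-\frac D2. \label{eq:Poh}
\end{equation}
By the first identity, $\int u_z\xi\,dy=D-D_z$. Thus
\begin{equation}
MU=2D-3D_z. \label{eq:U}
\end{equation}
Since $\partial_zG$ is odd and $z\partial_zG=-3z^2|y|^{-2}G\leq0$,
\begin{equation*}
\int\xi\,z\partial_z\varphi\,dy=\frac12\iint(z-\bar z)\,\partial_zG(y-\bar y)\,\xi(y)\xi(\bar y)\,dy\,d\bar y\leq0.
\end{equation*}
The second identity in \eqref{eq:Poh} now gives $0\leq D_z\leq D/2$. Hence $D/2\leq MU\leq2D$, and the assertion follows from $D/M=E/P$.
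\end{proof}

\subsection{The decay of the energy}

\begin{lem}\label{l:energy}
For all $t\geq0$,
\begin{equation}
\ell(t)^2\geq\ell_0^2+\frac45j^2\nu t,\qquad E(t)\geq E(0)-2\nu P\|\xi_0\|_{L^\infty}t. \label{eq:Edecay}
\end{equation}
\end{lem}

\begin{proof}
We apply \eqref{eq:LE} with $n=5$, $g=\xi$, and $a=\ell$. By \eqref{eq:5D} and \eqref{eq:ell},
\begin{equation*}
2\pi E\leq\frac{P^2}{2\ell^3}+\frac{\pi\ell^2}{j^2}Z=\frac{4\pi}{5}E+\frac{\pi\ell^2}{j^2}Z.
\end{equation*}
This is \eqref{eq:EZP}. Since $P$ is constant,
\begin{equation*}
\frac{d}{dt}\ell^2=-\frac23\ell^2\frac{E'}{E}=\frac23\nu\ell^2\frac ZE\geq\frac45j^2\nu.
\end{equation*}
The second estimate follows from \eqref{eq:basic} and $Z=\int_{\R^3}r^2\xi^2dx\leq2P\|\xi_0\|_{L^\infty}$.
\end{proof}

\begin{rem}
The constant $4j^2/5=16.15\cdots$ is close to the value of the linear theory: the Stokes ring has $\ell^2=(30\sqrt{2\pi})^{2/3}\nu t=17.81\cdots\nu t$. If $\xi$ is radial in $\R^5$, then $D_z=D/5$ and \eqref{eq:U} gives $U=7E/(5P)$. This recovers the speed of Hill's vortex, as well as the drift $\frac{7}{15}P(8\pi\nu t)^{-3/2}$ of the Stokes ring found in \cite{RC93}.
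\end{rem}

\subsection{The velocity estimates}
We set $V(t)=\|u(t)\|_{L^\infty}$. We use the inequality of Feng--\v{S}ver\'ak \cite{FS15} in the form given in \cite[Proposition 2.6]{GS15}: the velocity induced by an axisymmetric vorticity $\omega e_\theta$ satisfies
\begin{equation}
\|u\|_{L^\infty}\leq C\left(\iint r|\omega|\,dr\,dz\right)^{\frac12}\left\|\frac\omega r\right\|_{L^\infty}^{\frac12}. \label{eq:FS}
\end{equation}

\begin{prop}\label{p:V}
At each time,
\begin{equation}
V\leq C(\Gamma R)^{\frac12}\|\xi\|_{L^\infty}^{\frac12},\qquad V\leq CP^{\frac25}\|\xi\|_{L^\infty}^{\frac35}, \label{eq:V1}
\end{equation}
\begin{equation}
0\leq\varphi\leq\frac V2,\qquad U\leq V,\qquad\int|F|\,dy\leq\frac32MV. \label{eq:V2}
\end{equation}
\end{prop}

\begin{proof}
The circulation does not increase (see Appendix A), and $\iint r^2\omega\,dr\,dz=\Gamma R^2$. By the Cauchy--Schwarz inequality, $\iint r\omega\,dr\,dz\leq\Gamma R$, and \eqref{eq:FS} gives the first bound.

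For the second, we split $\omega$ at $r=\rho$. By \eqref{eq:FS}, the outer part induces a velocity at most $C(P\|\xi\|_{L^\infty}/\rho)^{1/2}$. By the Biot--Savart law, the inner part induces a velocity at most
\begin{equation*}
\frac{\rho\|\xi\|_{L^\infty}}{4\pi}\sup_{x\in\R^3}\int_{\{\bar r<\rho\}}\frac{d\bar x}{|x-\bar x|^2}\leq C\rho^2\|\xi\|_{L^\infty}.
\end{equation*}
We take $\rho^5=P/\|\xi\|_{L^\infty}$ and obtain \eqref{eq:V1}.

By \eqref{eq:BS}, $r^2\varphi(r,z)=\int_0^rs\,u_z(s,z)\,ds\leq r^2V/2$. Thus $D\leq MV/2$. The remaining bounds follow from $MU\leq2D$ and Proposition \ref{p:flux}.
\end{proof}

\begin{lem}\label{l:V}
For all $t>0$,
\begin{equation}
V(t)\leq C\,\frac\Gamma R\min\left\{\tau^{-\frac34},\tau^{-\frac32}\right\}. \label{eq:V3}
\end{equation}
In particular, $\int_0^\infty V\,dt\leq C\Lambda$ and $tV(t)\leq C\Lambda$.
\end{lem}

\begin{proof}
By Lemma \ref{l:Nash}, $\|\xi(t)\|_{L^\infty}\leq C\Gamma(\nu t)^{-3/2}$ and $\|\xi(t)\|_{L^\infty}\leq CP(\nu t)^{-5/2}$. We insert these into the first and the second bound of \eqref{eq:V1}, respectively. The last assertions follow from $t=R^2\tau/\nu$.
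\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{eq:ell}, $2E/P=5P/(4\pi\ell^3)$. Thus (i) follows from Lemmas \ref{l:speed} and \ref{l:energy}. The assertion (ii) follows from \eqref{eq:V2} and Lemma \ref{l:V}.

By (i), $X$ is increasing, and integrating \eqref{eq:speed} gives the upper bound in \eqref{eq:range}. We set $t_0=E(0)/(2\nu P\|\xi_0\|_{L^\infty})$. By \eqref{eq:speed} and \eqref{eq:Edecay},
\begin{equation}
U(t)\geq\frac{E(0)}{2P}\left(1-\frac{t}{t_0}\right)_+,\qquad X(t)\geq\frac{E(0)}{4P}\min\{t,t_0\}. \label{eq:Xlow}
\end{equation}
This gives the lower bound in \eqref{eq:range}.

We now assume \eqref{eq:K}. Any two points of the support of $\xi_0$ in $\R^5$ are at distance at most $2KR$. Hence $D(0)\geq M^2/(8\pi^2(2KR)^3)$. Since $M=2\pi^2\Gamma R^2$,
\begin{equation}
\frac{E(0)}{P}\geq\frac{\Gamma}{32K^3R},\qquad t_0\geq\frac{R^2}{64K^4\nu}. \label{eq:t0}
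\end{equation}
Thus $X(t)\geq c_K\Lambda\min\{\tau,1\}$. On the other hand, $U\leq V\leq C\sqrt K\,\Gamma/R$ by \eqref{eq:V1} and \eqref{eq:basic}, and $X\leq C\Lambda$ by (ii). Thus $X(t)\leq C_K\Lambda\min\{\tau,1\}$. Since $S(t)$ is comparable to $\Lambda\min\{\tau,1\}$, we obtain \eqref{eq:traj}.
\end{proof}

\section{The final period of decay}

We deduce Theorem \ref{t:final} from the conservation law \eqref{eq:CL}. Let $H_t$ be the kernel of $e^{\nu t\Delta}$ in $\R^5$. Then $\xi_S=MH_t$ and
\begin{equation*}
\delta(t)=M^{-1}\|\xi(t)-MH_t\|_{L^1(\R^5)},\qquad\|\nabla H_t\|_{L^1(\R^5)}\leq C(\nu t)^{-\frac12}.
\end{equation*}

\subsection{The moment estimates}

\begin{prop}\label{p:moment}
For all $t>0$,
\begin{equation}
\mu(t):=\frac1M\int|y|\,\xi\,dy\leq\sigma+\sqrt{10\nu t}+C\Lambda,\qquad\frac1M\int\varphi^2dy\leq\frac{CP}{\sqrt{\nu t}}. \label{eq:moment}
\end{equation}
\end{prop}

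\begin{proof}
We set $\zeta(\cdot,s)=H_{t-s}*|\cdot|$ for $0\leq s<t$. Then $|\nabla\zeta|\leq1$ and $\zeta(y,0)\leq|y|+\sqrt{10\nu t}$. By \eqref{eq:CL} and \eqref{eq:V2},
\begin{equation*}
\frac{d}{ds}\int\zeta\xi\,dy=\int\nabla\zeta\cdot F\,dy\leq\frac32MV(s).
\end{equation*}
Integrating in $s$ and applying Lemma \ref{l:V}, we obtain the first estimate.

By \eqref{eq:level}, $|\{\varphi>\lambda\}|\leq C(M/\lambda)^{5/3}$ for all $\lambda>0$. Since $\varphi\leq V/2$,
\begin{equation*}
\int\varphi^2dy=\int_0^{V/2}2\lambda\,|\{\varphi>\lambda\}|\,d\lambda\leq CM^{\frac53}V^{\frac13}.
\end{equation*}
The second estimate follows from $V\leq CP(\nu t)^{-3/2}$.
\end{proof}

\begin{rem}\label{r:gap}
The mean of $|y-\bar y|$ with respect to $M^{-2}\xi(y)\xi(\bar y)\,dy\,d\bar y$ is at most $2\mu$. By Jensen's inequality, $D\geq M^2/(8\pi^2(2\mu)^3)$. Under \eqref{eq:K}, Lemma \ref{l:speed} and \eqref{eq:moment} therefore give
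\begin{equation*}
U(t)\geq c_KP\left(R+\Lambda+\sqrt{\nu t}\right)^{-3}.
\end{equation*}
Together with \eqref{eq:Xlow} and \eqref{eq:t0}, this shows that $U(t)\geq c_KP(R^2+\nu t)^{-3/2}$ for $\tau\leq(128K^4)^{-1}$ and for $\tau\geq\Rey^2$.
\end{rem}

\subsection{The convergence rate}

\begin{proof}[Proof of Theorem \ref{t:final}]
We first show the upper bounds. By \eqref{eq:CL},
\begin{equation*}
\xi(t)-MH_t=(H_t*\xi_0-MH_t)-\int_0^t\nabla\cdot\left(H_{t-s}*F(s)\right)ds.
\end{equation*}
Since $\|H_t(\cdot-\bar y)-H_t\|_{L^1}\leq C|\bar y|(\nu t)^{-1/2}$, the estimate \eqref{eq:V2} implies
\begin{equation*}
\delta(t)\leq\frac{C\sigma}{\sqrt{\nu t}}+C\int_0^t\frac{V(s)}{\sqrt{\nu(t-s)}}\,ds.
\end{equation*}
We use $\int_0^\infty V\,ds\leq C\Lambda$ on $(0,t/2)$ and $V(s)\leq C\Lambda/t$ on $(t/2,t)$, and obtain \eqref{eq:F1}.

From now on, we assume \eqref{eq:K} and $\Rey\geq1$. Then $R\leq\Lambda$ and $\sigma\leq K\Lambda$. The upper bound in \eqref{eq:F2} follows from \eqref{eq:F1} and $\delta\leq2$. We prove the lower bound in two cases.

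\medskip
\noindent Case 1. \textit{Short times.}
We take a ball $B=B(0,C\sqrt{\nu t})$ such that $\int_BH_t\,dy\geq3/4$. By \eqref{eq:basic} and \eqref{eq:K},
\begin{equation*}
\frac1M\int_B\xi\,dy\leq CK\tau^{\frac52}.
\end{equation*}
Thus there exists $\tau_K>0$, depending only on $K$, such that $\delta(t)\geq1/2$ for $\tau\leq\tau_K$.

\medskip
\noindent Case 2. \textit{Times with $\tau\geq\tau_K$.}
We fix such a time $t$. By \eqref{eq:traj}, $X(t)\geq c_K\Lambda$. We detect this displacement with a bounded test function. For $A\geq1$, we set
\begin{equation*}
L=A(\Lambda+\sqrt{\nu t}),\qquad m(s)=\frac1M\int L\sin\frac zL\;\xi(y,s)\,dy,\qquad\chi(z)=1-\cos\frac zL.
\end{equation*}
Since $H_t$ is even in $z$,
\begin{equation}
m(t)\leq L\delta(t). \label{eq:m1}
\end{equation}
By \eqref{eq:CL} and Lemma \ref{l:speed},
\begin{equation*}
m'=-\frac{\nu}{L^2}m+U-\frac1M\int\chi F_z\,dy.
\end{equation*}
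Since $U\geq0$ and $\nu t\leq L^2$, solving this equation gives
\begin{equation}
m(t)\geq e^{-1}X(t)-|m(0)|-\frac1M\int_0^t\!\!\int\chi|F|\,dy\,ds. \label{eq:m2}
\end{equation}
By $X(0)=0$ and $|L\sin(z/L)-z|\leq z^2/L$, we have $|m(0)|\leq K^2R^2/L\leq K^2\Lambda/A$. Integration by parts gives
\begin{equation*}
\int\chi|\nabla\varphi|^2dy=\int\chi\varphi\xi\,dy+\frac12\int\chi''\varphi^2dy.
\end{equation*}
We use $0\leq\chi\leq|z|/L$, $|\chi''|\leq L^{-2}$, and $\varphi\leq V/2$. By Propositions \ref{p:flux} and \ref{p:moment},
\begin{equation*}
\frac1M\int\chi|F|\,dy\leq\frac{3V(s)\mu(s)}{2L}+\frac{CP}{L^2\sqrt{\nu s}}.
\end{equation*}
Here $\mu(s)\leq C_KL/A$ for $s\leq t$, and $P/\nu=\pi\Lambda R$. By Lemma \ref{l:V},
\begin{equation*}
\frac1M\int_0^t\!\!\int\chi|F|\,dy\,ds\leq\frac{C_K\Lambda}{A}+\frac{C\Lambda R\sqrt{\nu t}}{L^2}\leq\frac{C_K\Lambda}{A}.
\end{equation*}
We take $A$ large, depending only on $K$. Then \eqref{eq:m2} gives $m(t)\geq c_K\Lambda$, and \eqref{eq:m1} yields
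\begin{equation*}
\delta(t)\geq c_K\frac{\Lambda}{\Lambda+\sqrt{\nu t}}=c_K\frac{\Rey}{\Rey+\sqrt\tau}.\qedhere
\end{equation*}
\end{proof}

\section{Vortex pairs}

It is classical that the Dirichlet quotient $Z/E$ of a planar flow does not increase, as a consequence of the Cauchy--Schwarz inequality; see, e.g., \cite{MW06}. We improve that inequality by a fixed factor for non-negative functions and deduce Theorem \ref{t:pair}. We compare kernels in both physical and Fourier space, as in the linear programming bounds of Cohn--Elkies \cite{CE03}.

\subsection{The improved interpolation inequality}

\begin{prop}\label{p:Bessel}
For all $s\geq0$,
\begin{equation}
1-J_0(s)\geq(1+\beta)\left(\frac{2s^2}{c_0^2}-\frac{s^4}{c_0^4}\right). \label{eq:Bessel}
\end{equation}
\end{prop}

\begin{proof}
For $s\geq\sqrt2c_0$, the right-hand side is non-positive and $J_0\leq1$. Let $c_0<c_1<\cdots$ be the positive zeros of $J_1$. Since $c_1=7.0155\cdots>\sqrt2c_0$, it suffices to consider $0\leq s\leq c_1$.

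Let $h$ be the left-hand side minus the right-hand side. Then $h(0)=h(c_0)=0$. By $J_0'=-J_1$ and the product formula for $J_1$,
\begin{equation*}
h'(s)=s\left(1-\frac{s^2}{c_0^2}\right)p(s),\qquad p(s)=\frac12\prod_{i\geq1}\left(1-\frac{s^2}{c_i^2}\right)-\frac{4(1+\beta)}{c_0^2}.
\end{equation*}
The function $p$ is strictly decreasing on $[0,c_1]$. By Rolle's theorem, it vanishes at some $s_*\in(0,c_0)$. Thus $h$ increases on $[0,s_*]$, decreases on $[s_*,c_0]$, and increases on $[c_0,c_1]$. Hence $h\geq0$.
\end{proof}

\begin{lem}\label{l:width}
Every non-negative Schwartz function $g$ on $\R^4$ satisfies
\begin{equation}
\|\nabla g\|_{L^2}^2\int_{\R^4}(G*g)\,g\,dy\geq(1+\beta)\|g\|_{L^2}^4. \label{eq:width}
\end{equation}
\end{lem}

\begin{proof}
We may assume $g\not\equiv0$. For $L>0$, we set $G_L=G1_{B(0,L)}$. The mean of $e^{-ik\cdot y}$ over the sphere $|y|=\rho$ is $2J_1(\rho|k|)/(\rho|k|)$. Thus
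\begin{equation*}
\widehat{G_L}(k)=\frac{1}{|k|}\int_0^LJ_1(\rho|k|)\,d\rho=\frac{1-J_0(L|k|)}{|k|^2}.
\end{equation*}
By \eqref{eq:Bessel}, $\widehat{G_L}(k)\geq(1+\beta)(2\lambda-\lambda^2|k|^2)$ for $\lambda=L^2/c_0^2$. Since $g\geq0$ and $G\geq G_L$, Plancherel's theorem gives
\begin{equation*}
\int(G*g)g\,dy\geq\int(G_L*g)g\,dy\geq(1+\beta)\left(2\lambda\|g\|_{L^2}^2-\lambda^2\|\nabla g\|_{L^2}^2\right).
\end{equation*}
We choose $L$ so that $\lambda=\|g\|_{L^2}^2/\|\nabla g\|_{L^2}^2$ and obtain \eqref{eq:width}.
\end{proof}

\subsection{Application to the energy}

\begin{proof}[Proof of Theorem \ref{t:pair}]
The solution remains odd in $x_2$ and non-negative in $\R^2_+$, and it is a Schwartz function for $t>0$. The impulse $P$ is conserved, and $E$ and $Z$ are positive and continuous on $[0,\infty)$. For $t>0$,
\begin{equation*}
E'=-\nu Z,\qquad Z'=-2\nu Y,\qquad Y=\int_{\R^2_+}|\nabla\omega|^2dx.
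\end{equation*}
We use the four-dimensional transform of \cite{Ya91}, \cite{ACJ}. Namely, we regard $g=\omega/x_2$ as a function of $y=(y',x_1)\in\R^3\times\R$ with $x_2=|y'|$. It is a non-negative Schwartz function. We have $dy=4\pi x_2^2dx$, $\Delta_yg=(\Delta_x\omega)/x_2$, and $G*g=\psi/x_2$ for the stream function $\psi$. Hence
\begin{equation*}
\int g\,dy=4\pi P,\quad\int(G*g)g\,dy=8\pi E,\quad\int g^2dy=4\pi Z,\quad\int|\nabla g|^2dy=4\pi Y.
\end{equation*}

The estimate \eqref{eq:LE} with $n=4$ and $a^2=P^2/(\pi E)$ gives $Z\geq\pi c_0^2E^2/P^2$, which is the inequality of \cite[Theorem 1.4]{ACJ}. Thus $(1/E)'\geq\pi c_0^2\nu/P^2$, and the upper bound in \eqref{eq:pair} follows.

By Lemma \ref{l:width}, $2EY\geq(1+\beta)Z^2$. Therefore
\begin{equation*}
\frac{d}{dt}\frac EZ=\nu\left(\frac{2EY}{Z^2}-1\right)\geq\beta\nu.
\end{equation*}
It follows that
\begin{equation*}
\frac{d}{dt}\log E=-\nu\frac ZE\geq-\nu\left(\frac{E(0)}{Z(0)}+\beta\nu t\right)^{-1}.
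\end{equation*}
Integrating in time, we obtain the lower bound in \eqref{eq:pair}.
\end{proof}

This argument does not apply to rings, because their enstrophy balance contains a stretching term.

\appendix

\section{Nash estimates}

We prove the sup-norm estimates used in Lemma \ref{l:V}. The bound in terms of $\Gamma$ is due to Feng--\v{S}ver\'ak \cite{FS15}, who applied the method of Nash \cite{Na58} to \eqref{eq:NS}. For the bound in terms of $P$, we modify the first step of the iteration. In this appendix, all norms and gradients are taken in $\R^3$.

\begin{prop}\label{p:Nash}
For $f\in H^1(\R^3)$ with $r^2f\in L^1(\R^3)$,
\begin{equation}
\|f\|_{L^2}^{\frac92}\leq C\|r^2f\|_{L^1}\|\nabla f\|_{L^2}^{\frac72}. \label{eq:WN}
\end{equation}
\end{prop}

\begin{proof}
We may assume $f\not\equiv0$. Let $\rho>0$. The translation by $4\rho e_1$ maps $\{r<2\rho\}$ into $\{r>2\rho\}$. Thus
\begin{equation*}
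\|f\|_{L^2(r<2\rho)}\leq\|f\|_{L^2(r>2\rho)}+4\rho\|\nabla f\|_{L^2}.
\end{equation*}
Let $f_\rho(x)$ be the mean of $f$ over $B(x,\rho)$, so that $\|f-f_\rho\|_{L^2}\leq\rho\|\nabla f\|_{L^2}$. On $\{r>2\rho\}$, this mean involves only the values of $f$ on $\{r>\rho\}$. By Young's inequality,
\begin{equation*}
\|f_\rho\|_{L^2(r>2\rho)}\leq C\rho^{-\frac32}\|f\|_{L^1(r>\rho)}\leq C\rho^{-\frac72}\|r^2f\|_{L^1}.
\end{equation*}
Hence $\|f\|_{L^2}\leq6\rho\|\nabla f\|_{L^2}+C\rho^{-7/2}\|r^2f\|_{L^1}$. We take $\rho=\|f\|_{L^2}/(12\|\nabla f\|_{L^2})$.
\end{proof}

\begin{lem}\label{l:Nash}
Every viscous vortex ring satisfies
\begin{equation*}
\|\xi(t)\|_{L^\infty}\leq C\min\left\{\Gamma(\nu t)^{-\frac32},\ P(\nu t)^{-\frac52}\right\},\qquad t>0.
\end{equation*}
\end{lem}

\begin{proof}
The operator on the right-hand side of \eqref{eq:NS} is $\nu(\Delta_x+2r^{-1}\partial_r)$, and $u$ is divergence free in $\R^3$. For $q\geq1$,
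\begin{equation*}
\int_{\R^3}\frac2r\partial_r\xi^q\,dx=-4\pi\int_\R\xi^q(0,z)\,dz\leq0.
\end{equation*}
Thus every norm $\|\xi\|_{L^q}$ is non-increasing. In particular, $\|\xi(t)\|_{L^1}\leq2\pi\Gamma$. Moreover,
\begin{equation}
\frac{d}{dt}\|\xi^p\|_{L^2}^2\leq-2\nu\|\nabla\xi^p\|_{L^2}^2,\qquad p\geq1. \label{eq:Lp}
\end{equation}
We apply Nash's inequality $\|f\|_{L^2}^{10/3}\leq C\|\nabla f\|_{L^2}^2\|f\|_{L^1}^{4/3}$ to $f=\xi^p$ and integrate \eqref{eq:Lp} to obtain
\begin{equation}
\|\xi(s+h)\|_{L^{2p}}\leq\left(C(\nu h)^{-\frac34}\right)^{\frac1p}\|\xi(s)\|_{L^p},\qquad s\geq0,\quad h>0. \label{eq:step}
\end{equation}
Starting from $s=t/2$, we use \eqref{eq:step} successively for $p=2,4,8,\dots$ with $h=t/(2p)$. Since $\sum1/p=1$ and $\sum(\log p)/p<\infty$ along this sequence,
\begin{equation}
\|\xi(t)\|_{L^\infty}\leq C(\nu t)^{-\frac34}\|\xi(t/2)\|_{L^2}. \label{eq:L2Linf}
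\end{equation}

By \eqref{eq:step} with $p=1$ and $s=0$, we have $\|\xi(t)\|_{L^2}\leq C\Gamma(\nu t)^{-3/4}$. By \eqref{eq:Lp} with $p=1$, \eqref{eq:WN}, and $\|r^2\xi\|_{L^1}=2P$, the function $Q=\|\xi\|_{L^2}^2$ satisfies
\begin{equation*}
Q'\leq-c\nu P^{-\frac47}Q^{\frac97}.
\end{equation*}
Thus $\|\xi(t)\|_{L^2}\leq CP(\nu t)^{-7/4}$. Inserting the two $L^2$ bounds into \eqref{eq:L2Linf} completes the proof.
\end{proof}

\end{document}
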